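\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[letterpaper,hmargin=1.0in,vmargin=1.0in]{geometry}
\parskip \smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\eps{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Explore}{\mathsf{Explore}}

\begin{document}
\title[Finding geodesics with few queries]{Finding geodesics in exponential last passage percolation by reading a vanishing fraction of the KPZ tube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In last passage percolation, the heaviest directed path between two points is called the \emph{geodesic}. When the weights are exponential, the geodesic from $(0,0)$ to $(n,n)$ wanders over a tube of width $n^{2/3}$, and dynamic programming finds it by reading the order $n^{5/3}$ weights in this tube. We show that almost all of these weights may be left unread. For some $\delta>0$, we give an adaptive algorithm that finds the exact geodesic and passage time with probability $1-\exp\{-c\log^2 n\}$, and whose expected number of queries and expected running time are at most $n^{5/3-\delta}$. Each weight outside two thin bands at the ends of the tube is read with probability at most $n^{-\delta}$. Thus a model in the KPZ universality class admits an exploration algorithm of polynomially small \emph{revealment}. We also show that every algorithm for this task needs at least order $n^{4/3}$ queries.
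\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The scaling theory of Kardar, Parisi and Zhang \cite{KPZ} attaches two exponents to optimal paths in a planar random medium. Over distance $n$, the weight of such a path fluctuates on the scale $n^{1/3}$, and its position on the scale $n^{2/3}$. Both predictions are theorems for exponential last passage percolation \cite{Joh,BCS}, the model studied here.

How much of the medium must be seen in order to find the optimal path? The second exponent gives an upper bound. With high probability the path stays in a tube of width of order $n^{2/3}$, so it may be found by dynamic programming on order $n^{5/3}$ sites. A much thinner tube is unlikely to contain it \cite{BB}, and we know of no earlier method that reads fewer sites. The existence of a sparse exploration has in fact been doubted. Algorithms that are unlikely to read any given site are a basic tool in critical percolation \cite{BKS,SS}, but Ahlberg and de la Riva \cite{AR} remark that this route does not seem easy to follow for passage times. Ahlberg, Hillairet and Toropova \cite{AHT} regard exploration methods as inadequate for last passage percolation, on the ground that large regions must be explored to identify the maximizing path.

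In this article we settle the question of whether a sparse exploration exists. It does: the optimal path can be found exactly, with overwhelming probability, after reading a polynomially small fraction of the tube.

\subsection{The model and the main results}
Assign independent rate one exponential weights $\omega_v$ to the sites of $\Z^2$. The weight of an up-right path is the sum of the weights of its sites, with the first site omitted. The \emph{passage time} $T(p;q)$ is the largest weight of an up-right path from $p$ to $q$. Almost surely, whenever such paths exist, exactly one attains the maximum. This is the \emph{geodesic} from $p$ to $q$. We write $\Gamma_n$ and $T_n$ for the geodesic and passage time from $(0,0)$ to $(n,n)$.

\subsubsection{Space and time coordinates}
From now on, the site $(i,j)$ is written as
\[
(x,t)=\big(\tfrac12(i-j),\tfrac12(i+j)\big),
\]
and $t$ is called time. The sites form the set $\Z^2\cup(\Z+\frac12)^2$, and paths take the steps $(\pm\frac12,\frac12)$. We write $\pi(t)$ for the position of a path $\pi$ at time $t$, and call the time interval that $\pi$ spans its \emph{lifetime}. In these coordinates, $\Gamma_n$ joins $(0,0)$ to $(0,n)$. When a path is regarded as a set, its first site is omitted, so that $|\Gamma_n|=2n$.

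\subsubsection{Algorithms and revealment}
An \emph{algorithm} reads weights one at a time, and eventually stops and gives an output. Each of its decisions is a function of the weights already read and of an independent source of randomness. Let $S$ be the set of sites read. The \emph{revealment} of a site $v$ is $\P(v\in S)$. All probabilities refer to the weights and the auxiliary randomness together. In measuring running time, we charge one unit for each query, memory access, arithmetic operation and comparison.

An unread weight may be arbitrarily large, so an algorithm that always outputs $T_n$ must read order $n^2$ weights. We therefore allow a small probability of error.

\begin{theorem}\label{t:main}
There exist $\delta,c>0$ such that, for all large $n$, some algorithm has the following properties.
\begin{itemize}
\item[(a)] It outputs $\Gamma_n$ and $T_n$ with probability at least $1-\exp\{-c\log^2 n\}$.
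\item[(b)] Both $\E|S|$ and its expected running time are at most $n^{5/3-\delta}$.
\item[(c)] Every site $(x,t)$ with $8\sqrt n\le t\le n-8\sqrt n$ has revealment at most $n^{-\delta}$.
\end{itemize}
\end{theorem}

Some restriction is needed in (c), since a site adjacent to an endpoint lies on $\Gamma_n$ with probability one half. Our second result limits the possible saving.

\begin{theorem}\label{t:lower}
Every algorithm satisfies
\begin{equation}\label{e:lower}
\big(\E|S\cap\Gamma_n|\big)^2\le \E|S|\cdot\Var(T_n).
\end{equation}
In particular, there exists $c>0$ such that, for all large $n$, any algorithm that outputs $\Gamma_n$ with probability at least $1/2$ has $\E|S|\ge c\,n^{4/3}$. The same holds with $T_n$ in place of $\Gamma_n$.
\end{theorem}

The optimal query exponent thus lies in $[4/3,5/3)$. We do not determine it, and the value of $\delta$ that our proof gives is extremely small.

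\subsection{Ideas of the proofs}
Cut a box of height $r$ into $M$ slabs of height $h=r/M$. Suppose that the geodesics across every slab but one have been found. Passage times across the missing slab can be predicted, without reading it, to within roughly $h^{1/3}$. This error is much smaller than the scale $r^{1/3}$ on which long routes differ. Most of the missing slab can therefore be ruled out, and we save a fraction of order $1/M$ of the work. A saving of this kind at each of order $\log n$ scales would give a power of $n$.

The difficulty is that the prediction sometimes fails. At a fixed value of $M$, failures occur with positive density, and their accumulated effect over distance $n$ far exceeds $n^{1/3}$. Making the predictions safer at the smaller scales forces $M$ to grow, and the savings then become summable.

We resolve this with a second operation, which reduces the error probability at almost no cost. We explore all the slabs by an unreliable procedure. Since slabs are independent, very few are mishandled, so long passage times are still known to good accuracy. This narrows the possible routes to a small part of the box, and only this part is explored again, by a more reliable procedure. The result is a family of mutually recursive procedures, indexed by a level of reliability $k\ge0$. Level zero skips a slab and calls level one. Level $k\ge1$ calls level $k-1$ everywhere, and level $k+1$ on a small set. We choose the parameters so that the overhead at level one is less than the saving at level zero.

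\subsection{Revealment in percolation and in KPZ}
For crossings of an $n\times n$ box in critical site percolation on the triangular lattice, following an interface from a random point gives revealment $n^{-1/4+o(1)}$. Schramm and Steif \cite{SS} used this to prove quantitative noise sensitivity, and the optimal number of queries is discussed in \cite{PSSW}. An interface can be traced by local decisions, whereas each step of a geodesic depends on distant weights. The proof of noise sensitivity for geometric last passage percolation in \cite{AHT} proceeds instead through influences. The cost of reading weights in shortest path problems has been studied in other settings; see \cite{HMPSS} for lazy evaluation in motion planning, and \cite{KSG} for approximate shortest paths in models of road networks.

Several of our ingredients have precedents. Lemma~\ref{l:step} adapts the argument, based on geodesic ordering and a mesh of starting points, by which Hammond and Sarkar \cite[Proposition~4.1]{HS} bound the increments of Poissonian geodesics. The comparison with stationary random walks in Section~\ref{s:records} is in the manner of \cite{CP,BBS}. Alternating a recursive gain with error reduction is an idea familiar from query complexity, as in \cite{HMW}. Finally, \eqref{e:lower} is a version for passage times of an inequality of O'Donnell and Servedio \cite{OS} for monotone Boolean functions.

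\subsection{Organization}
Section~\ref{s:inputs} states the results that we take from the literature, and Section~\ref{s:tools} develops geometric tools. The four sections that follow contain:
\begin{itemize}
\item the algorithm, and the proof of Theorem~\ref{t:main} given Proposition~\ref{p:explore};
\item the proof of Proposition~\ref{p:explore}, given Proposition~\ref{p:rare};
\item the proof of Proposition~\ref{p:rare};
\item and the proof of Theorem~\ref{t:lower}.
\end{itemize}
The letters $C$ and $c$ denote positive absolute constants that may change from line to line.

\section{Estimates from the exactly solvable theory}\label{s:inputs}
The shape function of the model is $\mu(x,h)=2h+2\sqrt{h^2-x^2}$. It satisfies
\begin{equation}\label{e:shape}
4h-2x^2/h\le\mu(x,h)\le4h\qquad\text{for }|x|\le h .
\end{equation}
Our first input is a weak form of \cite[Theorem~4.2]{BGZ}, combined with the estimate on mean passage times that follows from \cite[Theorem~2]{LR}.

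\begin{theorem}\label{t:dev}
Let $h$ be a sufficiently large integer. Let $I$ and $J$ be integer intervals with at most $h^{2/3}$ elements each, such that $|x-y|\le h/2$ for all $x\in I$ and $y\in J$. Then, for $s\ge1$,
\[
\P\Big(\max_{x\in I,\,y\in J}\big|T(x,0;y,h)-\mu(y-x,h)\big|>s\,h^{1/3}\Big)\le Ce^{-cs}.
\]
\end{theorem}

An \emph{upward ray of slope} $\sigma$ is an infinite path $\pi$, each finite piece of which is a geodesic, such that $\pi(t)/t\to\sigma$ as $t\to\infty$. The first assertion below is from \cite[Theorem~2.2]{Sep}. The second is a weak form of \cite[Proposition~1.5]{BBB}.

\begin{theorem}\label{t:rays}
Fix $\sigma\in[-\frac12,\frac12]$. Almost surely, exactly one upward ray of slope $\sigma$ starts from each site. The ray $\pi$ from $(x_0,t_0)$ satisfies, for $\ell,s\ge1$,
\[
\P\Big(\max_{0\le t\le\ell}|\pi(t_0+t)-x_0-\sigma t|>s\,\ell^{2/3}\Big)\le Ce^{-cs}.
\]
\end{theorem}

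By uniqueness, rays of a given slope merge if they meet, so they do not cross. Write $G(p;q)=\omega_p+T(p;q)$ for the passage time with both endpoints included. The next statement is contained in \cite[Theorem~3.3]{Sep}.

\begin{theorem}\label{t:bus}
Fix $\sigma\in[-\frac12,\frac12]$ and $t\in\frac12\Z$. There is a process $B$, indexed by the positions of the sites at time $t$ and defined up to an additive constant, such that almost surely
\[
B(y)-B(x)=\lim\big(G(y,t;q)-G(x,t;q)\big)
\]
as $q$ tends to infinity along any upward ray of slope $\sigma$. Moreover,
\[
B(x+1)-B(x)=\frac{\xi_x}{1-\alpha}-\frac{\xi'_x}{\alpha},\qquad \alpha=\frac{\sqrt{1+\sigma}}{\sqrt{1+\sigma}+\sqrt{1-\sigma}},
\]
where the $\xi_x$ and $\xi_x'$ are independent rate one exponential variables.
\end{theorem}

We call $B$ the upward \emph{Busemann walk} of slope $\sigma$ at time $t$. It is a function of the weights at times at least $t$. Note that $|\alpha-\frac12|\le|\sigma|/2$.

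Reversal of time preserves the law of the weights, and it maps geodesics to geodesics. Both theorems thus have downward versions. The downward ray of slope $\sigma$ from $(x_0,t_0)$ is near $x_0+\sigma t$ at time $t_0-t$. The downward Busemann walk at time $t$ has increments $\lim\big(T(q;y,t)-T(q;x,t)\big)$, and is a function of the weights at times at most $t$.

We also need two standard facts about a random walk $Z$ from zero whose step distribution is a fixed non-degenerate symmetric law with an exponential moment. For $\ell,m,s\ge1$,
\begin{equation}\label{e:rw}
\P\Big(\max_{i\le\ell}Z_i\le m\Big)\le Cm\,\ell^{-1/2},\qquad
\P\Big(\max_{i\le\ell}|Z_i|>s\,\ell^{1/2}\Big)\le Ce^{-cs}.
\end{equation}
The first is the gambler's ruin estimate \cite[Section~5.1]{LL}. The second follows from Doob's maximal inequality.

\section{Basic geometric tools}\label{s:tools}

\subsection{Ordering and crossing}
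\begin{lemma}\label{l:order}
Almost surely, the following statements hold.
\begin{itemize}
\item[(a)] If geodesics $\pi$ and $\pi'$ satisfy $\pi\le\pi'$ at times $t_1<t_2$, then they do so throughout $[t_1,t_2]$.
\item[(b)] If the geodesic from $p$ to $q'$ meets the geodesic from $p'$ to $q$, possibly at an endpoint, then
\[
T(p;q)+T(p';q')\ge T(p;q')+T(p';q).
\]
The same inequality holds for $G$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof.} Two paths can exchange their order only by visiting a common site. If (a) failed, there would be two distinct geodesics between a pair of common sites. For (b), exchange the parts of the two paths that follow a common site. Adding $\omega_p+\omega_{p'}$ to both sides gives the inequality for $G$. \qed

\subsection{Confinement and increments of geodesics}
Let $r\ge1$ and $a$ be integers, and let $\lambda$ exceed a large absolute constant. Set
\begin{equation}\label{e:windows}
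w=\lambda^3r^{2/3},\qquad K_i=[a-iw,\,a+iw]\quad\text{for }0\le i\le5 .
\end{equation}

\begin{lemma}\label{l:confine}
With probability at least $1-Ce^{-c\lambda}$, for each $0\le i\le4$, every geodesic with both endpoints in $K_i\times[0,r]$ lies in $K_{i+1}\times[0,r]$.
\end{lemma}

\noindent{\bf Proof.} Start upward rays of slope zero at time zero from integers nearest to the ten points $a\pm(i+\frac12)w$. By Theorem~\ref{t:rays}, with the stated probability none of them moves by more than $\lambda r^{2/3}\le w/2-1$ up to time $r$. Now apply Lemma~\ref{l:order}(a). \qed

We next introduce a second, smaller, time scale $h$. The triple $(r,h,\lambda)$ is \emph{admissible} if $h$ is a power of $8$ and the ratio $M=r/h$ satisfies $\lambda^{100}\le M\le h$. For such a triple, put
\begin{equation}\label{e:param}
\theta=M^{-1/12},\qquad\sigma=M^{-1/6}h^{-1/3},\qquad\Delta=\lambda^4h^{1/3}.
\end{equation}
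Then
\begin{equation}\label{e:ineq}
\sigma\le\tfrac12,\qquad\sigma h\le h^{2/3},\qquad\sigma\theta r=M^{1/12}r^{2/3}\ge100w,\qquad10wh^{-2/3}+3\le M .
\end{equation}

\begin{lemma}\label{l:step}
Let $(r,h,\lambda)$ be admissible, and fix an integer $t\in[0,r-h]$. With probability at least $1-CMe^{-c\lambda}$, we have
\[
|\pi(t+h)-\pi(t)|\le3\lambda h^{2/3}
\]
for every geodesic $\pi$ in $K_5\times[0,r]$ whose lifetime contains $[t,t+h]$ and has length at least $\theta r$.
\end{lemma}

\noindent{\bf Proof.} Call the multiples of $h^{2/3}$ within distance $h^{2/3}$ of $K_5$ mesh points. There are at most $M$ of them. For each mesh point $z$, take the upward rays of slopes $\pm\sigma$ from $(z,t)$, and the downward rays of slopes $\pm\sigma$ from $(z,t+h)$. By Theorem~\ref{t:rays}, with the stated probability each of these rays stays within $\lambda h^{2/3}$ of its straight line for duration $h$, and within $\lambda r^{2/3}\le w$ of it for duration $r$.

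Suppose that this occurs, and let $\pi$ be as in the statement, with lifetime $[t_1,t_2]$. At least one of $t_2-t$ and $t+h-t_1$ is no smaller than $\theta r/2$. Assume that the first is. Let $z$ be the least mesh point with $z\ge\pi(t)$, and consider the upward ray of slope $\sigma$ from $(z,t)$. At time $t_2$, its position is at least $z+50w-w$, which lies to the right of $K_5$. By Lemma~\ref{l:order}(a), $\pi$ is weakly to the left of this ray during $[t,t_2]$. Hence
\[
\pi(t+h)\le z+\sigma h+\lambda h^{2/3}\le\pi(t)+(2+\lambda)h^{2/3}.
\]
A ray of slope $-\sigma$ gives the matching lower bound. In the other case, use the downward rays. \qed

\subsection{A test that every geodesic passes}
Let $(r,h,\lambda)$ be admissible, and suppose that $w$ is an integer. For integers $t\in[\theta r,(1-\theta)r]$ and $x\in K_4$, define
\begin{equation}\label{e:F}
F_t(x)=T(p_0;x,t)+T(x,t;q_0),\qquad\text{where }p_0=(a-2w,0),\quad q_0=(a-2w,r).
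\end{equation}
Since $\theta r\ge100w$, paths exist between all the pairs of points that appear here and in the next proof. The single function $F_t$ constrains every geodesic that crosses the box $K_2\times[0,r]$.

\begin{lemma}\label{l:record}
Let $u,v\in K_2$, and suppose that the geodesic from $(u,0)$ to $(v,r)$ visits $(x,t)$, where $x\in K_4$. Then $F_t(y)\le F_t(x)$ for all $y\in K_4$ with $y\ge x$.
\end{lemma}

\noindent{\bf Proof.} Since $u,v\ge a-2w$, Lemma~\ref{l:order}(b) gives
\begin{align*}
T(p_0;y,t)-T(p_0;x,t)&\le T(u,0;y,t)-T(u,0;x,t),\\
T(y,t;q_0)-T(x,t;q_0)&\le T(y,t;v,r)-T(x,t;v,r).
\end{align*}
The sum of the right-hand sides is at most zero, because the geodesic visits $(x,t)$. \qed

Few points pass this test, even when an error of order $\Delta$ is tolerated. The proof of this fact is deferred to Section~\ref{s:records}.

\begin{proposition}\label{p:rare}
In the above setting, let $D\subset K_3$ be an integer interval with at most $h^{2/3}$ elements. The probability that some $x\in D$ satisfies
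\begin{equation}\label{e:near}
F_t(y)\le F_t(x)+2\Delta\qquad\text{for all }y\in K_4\text{ with }y\ge x
\end{equation}
is at most $C\lambda^2M^{-1/12}+Ce^{-c\lambda}$.
\end{proposition}

\section{A recursive exploration: Proof of Theorem \ref{t:main}}\label{s:alg}

\subsection{Parameters}
Let $L$ be a large integer. For $k\ge0$, set
\[
L_k=100^kL,\qquad M_k=8^{L_k},\qquad\lambda_k=L_k^4,\qquad\eps_k=\exp\{-L_k^2\}.
\]
Thus $M_{k+1}=M_k^{100}$ and $\lambda_{k+1}=10^8\lambda_k$. For any fixed $c,C>0$, the quantities
\begin{equation}\label{e:small}
\lambda_k^CM_k^{-c},\qquad M_{k+1}^C\,\eps_k,\qquad M_k^C\big(e^{-c\lambda_k}+\eps_{k+1}\big)/\eps_k
\end{equation}
tend to zero as $L\to\infty$, uniformly in $k$. We will use this finitely many times, and $L$ is fixed large enough for all of these uses.

\subsection{The procedure}
We define a deterministic procedure $\Explore(k,r,I,t_0)$. Its arguments are a \emph{level} $k\ge0$, a height $r$ that is a power of $8$, a finite integer interval $I$, and an integer starting time $t_0$. It reads only sites with times in $(t_0,t_0+r]$, and it commutes with translations by $\Z^2$. We describe it for $t_0=0$.

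Write $M=M_k$, $\lambda=\lambda_k$ and $w=\lambda^3r^{2/3}$. Cut $I$, from left to right, into \emph{blocks} of $w$ integers, the last of which may be shorter. To a block with left endpoint $a$ we attach the windows $K_i$ of \eqref{e:windows}. A block $J$ is \emph{served} if the procedure reads every geodesic from $(u,0)$ to $(v,r)$ with $u\in J$ and $|u-v|\le w$.

\noindent{\bf The case $r<M^2$.} Read all sites with times in $(0,r]$ and positions within distance $3w$ of $I$.

\noindent{\bf The case $r\ge M^2$.} Put $h=r/M$. The triple $(r,h,\lambda)$ is admissible, and we define $\theta$ and $\Delta$ by \eqref{e:param}. For $0\le j<M$, \emph{slab} $j$ is the set of sites with times in $(jh,(j+1)h]$. It is \emph{inner} if $jh\in[\theta r,(1-\theta)r]$. Let $I^+$ be the set of integers within distance $5w$ of $I$. Cut $I^+$, from left to right, into \emph{cells} of $h^{2/3}$ integers, the last of which may be shorter. There are three steps.

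\noindent\emph{Step 1: survey.} If $k\ge1$, run $\Explore(k-1,h,I^+,jh)$ for every $j$. If $k=0$, run $\Explore(1,h,I^+,jh)$ for every $j\ne M/2$.

\noindent\emph{Step 2: marking.} For each block, form a weighted directed graph. Its vertices are the sites of $K_5\times[0,r]$ that were read in Step~1, or whose time is a multiple of $h$. It has edges of two kinds.
\begin{itemize}
\item Each lattice step between vertices that ends at a site read in Step~1 is an edge, and carries the weight of that site.
\item Whenever $x,y\in K_5$ satisfy $|x-y|\le3\lambda h^{2/3}$, there is a \emph{bridge} from $(x,jh)$ to $(y,(j+1)h)$. Every bridge has weight $4h-20\lambda^2h^{1/3}$.
\end{itemize}
For an inner slab $j$ and $x\in K_4$, let $\widehat F_j(x)$ be the largest weight of a path in this graph from $p_0$ to $q_0$ through $(x,jh)$, where $p_0$ and $q_0$ are as in \eqref{e:F}. Such a path can be made from bridges alone. The block \emph{marks} $x\in K_3$ in slab $j$ if
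\[
\widehat F_j(y)\le\widehat F_j(x)+\Delta\qquad\text{for all }y\in K_4\text{ with }y\ge x .
\]
A cell is \emph{live} in an inner slab if some block marks one of its points in that slab. In the other slabs, every cell is live.

\noindent\emph{Step 3: completion.} If $k\ge1$, run $\Explore(k+1,h,D,jh)$ for every $j$ and every cell $D$ that is live in slab $j$. If $k=0$, do this only for $j=M/2$.

The recursion terminates because the height decreases. No information is passed to a call beyond its four arguments, so \emph{the behaviour of a call is a function of the weights in its own slab}. A site may be read by several calls, and we count queries with multiplicity.

\begin{proposition}\label{p:explore}
For large enough $L$, there exist $\eta>0$ and numbers $A_k\le M_k^{10^{-5}}$ such that every call $\Explore(k,r,I,t_0)$ has the following properties.
\begin{itemize}
\item[(a)] Each block is served with probability at least $1-\eps_k$.
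\item[(b)] The number $N$ of queries satisfies
\[
(\E N^2)^{1/2}\le8A_k\,r^{1-\eta}\big(|I|+20\lambda_k^3r^{2/3}\big).
\]
\end{itemize}
\end{proposition}

We prove the proposition in Section~\ref{s:analysis}. The main theorem follows by tiling the tube with randomly shifted calls.

\subsection{The algorithm}
\noindent{\bf Proof of Theorem \ref{t:main}.}
Let $k$ be the largest index with $M_k\le n^\eta$. Since $M_k^{100}>n^\eta$, the quantity $L_k$ has order $\log n$, and $\lambda=\lambda_k$ has order $\log^4n$. Let $h$ be the power of $8$ in $[\sqrt n,8\sqrt n)$, and put $w=\lambda^3n^{2/3}$. The triple $(n,h,\lambda)$ is admissible for large $n$.

Choose $(\zeta,\tau)$ uniformly from $\{0,\dots,h^{2/3}-1\}\times\{0,\dots,h-1\}$. For $x\in\Z$, let $D_x=\{x,\dots,x+h^{2/3}-1\}$. Run $\Explore(k,h,D_x,t)$ for every
\begin{equation}\label{e:grid}
(x,t)\in(\zeta+h^{2/3}\Z)\times(\tau+h\Z)
\end{equation}
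such that $D_x$ meets $[-w,w]$ and $[t,t+h]\subset[0,n]$. This leaves uncovered a time interval of length less than $h$ at each end of $(0,n]$. At these times, read all sites with positions in $[-w,w]$. Output the heaviest path from $(0,0)$ to $(0,n)$ that has been read, if there is one, together with its weight.

\emph{Correctness.} Apply Lemmas~\ref{l:confine} and~\ref{l:step} with $r=n$ and $a=0$. With probability at least $1-Cn^2e^{-c\lambda}$, the geodesic $\Gamma_n$ stays in $[-w,w]$ and satisfies $|\Gamma_n(t+h)-\Gamma_n(t)|\le\lambda^3h^{2/3}$ for every integer $t\in[0,n-h]$. There are at most $3\lambda^3(n/h)^{5/3}\le n$ calls, each with a single block. By Proposition~\ref{p:explore}(a), all of these blocks are served with probability at least $1-n\eps_k$. When both events occur, $\Gamma_n$ is read and the output is correct. This proves (a).

\emph{Queries.} By Proposition~\ref{p:explore}(b), the number $N$ of queries in one of the calls satisfies
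\begin{equation}\label{e:onecall}
\E N\le168\lambda^3A_kh^{5/3-\eta}\le n^{-\eta/3}h^{5/3}.
\end{equation}
The two end intervals account for at most $Chw\le C\lambda^3n^{7/6}$ queries. The expected total is thus at most $C\lambda^3n^{5/3-\eta/3}$.

\emph{Revealment.} A site $v$ as in (c) can be read only by one of the calls. Each $(x,t)\in\Z^2$ satisfies \eqref{e:grid} with probability $h^{-5/3}$. By translation invariance and \eqref{e:onecall},
\[
\P(v\in S)\le h^{-5/3}\sum_{(x,t)\in\Z^2}\P\big(\Explore(k,h,D_0,0)\text{ reads }v-(x,t)\big)\le h^{-5/3}\,\E N\le n^{-\eta/3}.
\]

\emph{Running time.} The recursion has depth at most $\log n$. A call at level $k'$ makes further calls only if $M_{k'}^2\le n$, so all the coordinates that occur are polynomially bounded in $n$. A site can therefore be stored or looked up in a search tree in time $O(\log n)$.

Consider Step~2 of any call, in the notation of that call. For each block, one forward and one backward pass of dynamic programming compute all the functions $\widehat F_j$. Since the bridges have equal weights, their effect across a slab is a sliding window maximum, which is computed in time linear in the length of $K_5$. The marks are found from running maxima. Each position lies in at most eleven of the windows $K_5$. Step~2 thus takes time $O\big((N_1+M|I^+|)\log n\big)$, where $N_1$ is the number of queries in Step~1.

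By induction, every call makes at least as many queries as its interval has elements. Hence $N_1\ge(M-1)|I^+|$. The time that a call spends outside its subcalls is therefore $O(\log n)$ times its number of queries. Summing over the depths of the recursion, and adding the final pass of dynamic programming, we find that the running time is $O(\log^2n)$ times the total number of queries. Parts (b) and (c) follow with $\delta=\eta/4$. \qed

\section{Accuracy and cost of the exploration: Proof of Proposition \ref{p:explore}}\label{s:analysis}
Each part of the proposition is proved by induction on $r$, for all $k$ and $I$ at once. We take $t_0=0$ and keep the notation from the definition of the procedure.

\subsection{Accuracy}
Suppose that $r\ge M^2$, and fix a block. Call slab $j$ \emph{good} if Step~1 makes a call for this slab, and that call serves each of its own blocks that meets $K_5$. Otherwise call it \emph{bad}. The width parameter of any subcall is at least $10^{-24}\lambda^3h^{2/3}\ge3\lambda h^{2/3}$. So, in a good slab, Step~1 reads every geodesic across the slab that starts in $K_5$ and has displacement at most $3\lambda h^{2/3}$.

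Let $\mathsf G$ be the event that the following four statements hold.
\begin{itemize}
\item[(G1)] The conclusion of Lemma~\ref{l:confine}.
\item[(G2)] The conclusion of Lemma~\ref{l:step}, for $t=jh$ and every $0\le j<M$.
\item[(G3)] The passage time between the ends of each bridge lies in $[4h-20\lambda^2h^{1/3},\,4h+\lambda h^{1/3}]$.
\item[(G4)] If $k\ge1$, at most $\lambda$ slabs are bad. If $k=0$, only slab $M/2$ is bad.
\end{itemize}

\begin{lemma}\label{l:approx}
Suppose that Proposition~\ref{p:explore}(a) holds at height $h$. Then $\P(\mathsf G^c)\le\eps_k/2$. On $\mathsf G$, for every inner slab $j$ and every $x\in K_4$,
\begin{equation}\label{e:approx}
F_{jh}(x)-\Delta\le\widehat F_j(x)\le F_{jh}(x).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} The ends of the bridges are covered by at most $M^3$ pairs of intervals to which Theorem~\ref{t:dev} applies. We use that theorem with $s=\lambda$, together with \eqref{e:shape} and Lemmas~\ref{l:confine} and~\ref{l:step}. It follows that (G1)--(G3) hold with probability at least $1-CM^3e^{-c\lambda}$.

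At most $M$ blocks of a subcall meet $K_5$. When $k=0$, statement (G4) therefore fails with probability at most $M^2\eps_1$. When $k\ge1$, the slabs are bad independently, each with probability at most $M\eps_{k-1}$. In this case, (G4) fails with probability at most
\[
\binom M\lambda(M\eps_{k-1})^\lambda\le(M^2\eps_{k-1})^\lambda\le e^{-\lambda}.
\]
The bound on $\P(\mathsf G^c)$ now follows from \eqref{e:small}.

Assume that $\mathsf G$ occurs. By (G3), replacing a bridge with the geodesic between its ends does not decrease weight. This gives the upper bound in \eqref{e:approx}.

For the lower bound, consider the two geodesics whose weights add up to $F_{jh}(x)$. By (G1), they lie in $K_5\times[0,r]$. Their lifetimes have length at least $\theta r$, so by (G2) their displacement across any slab is at most $3\lambda h^{2/3}$. The piece in a good slab is thus a path in the graph. The piece in a bad slab can be replaced with a bridge, and by (G3) this loses at most $21\lambda^2h^{1/3}$. By (G4), the total loss is at most $21\lambda^3h^{1/3}\le\Delta$. \qed

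\noindent{\bf Proof of Proposition \ref{p:explore}(a).}
Fix a block $J$. Let $\pi$ be any geodesic from $(u,0)$ to $(v,r)$ with $u\in J$ and $|u-v|\le w$, so that $u,v\in K_2$. If $r<M^2$, then Lemma~\ref{l:confine} shows that all such $\pi$ are read with probability at least $1-Ce^{-c\lambda}\ge1-\eps_k$.

Let $r\ge M^2$. Let $\mathsf H$ be the event that, for every $j$ and every cell $D$ that meets $K_3$, the call $\Explore(k+1,h,D,jh)$ would serve its single block $D$ if it were run. By the inductive hypothesis, $\P(\mathsf H^c)\le M^2\eps_{k+1}\le\eps_k/2$.

Suppose that $\mathsf G\cap\mathsf H$ occurs. Then $\pi$ stays in $K_3$, and its displacement across each slab is at most $3\lambda h^{2/3}$. Let $j$ be inner and put $x=\pi(jh)$. For $y\in K_4$ with $y\ge x$, Lemma~\ref{l:record} and \eqref{e:approx} give
\[
\widehat F_j(y)\le F_{jh}(y)\le F_{jh}(x)\le\widehat F_j(x)+\Delta .
\]
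Thus $x$ is marked. So, for every $j$, the cell that contains $\pi(jh)$ is live in slab $j$. If $k\ge1$, Step~3 reads the whole of $\pi$. If $k=0$, Step~3 reads the piece in slab $M/2$, and Step~1 reads the other pieces by (G4). Hence $J$ is served on $\mathsf G\cap\mathsf H$, an event of probability at least $1-\eps_k$. \qed

\subsection{Cost}
\begin{lemma}\label{l:live}
Let $r\ge M^2$. A given cell $D$ is live in a given inner slab with probability at most $\rho=\lambda^3M^{-1/12}$.
\end{lemma}

\noindent{\bf Proof.} At most eight blocks have a window $K_3$ that meets $D$. Fix one of them. On its event $\mathsf G$, any point that it marks satisfies \eqref{e:near}, by \eqref{e:approx}. Applying Proposition~\ref{p:rare} to $D\cap K_3$, we bound the probability in question by $8\big(\eps_k+C\lambda^2M^{-1/12}+Ce^{-c\lambda}\big)$. This is at most $\rho$, by \eqref{e:small}. \qed

When $k\ge1$, the event that a cell is live may be correlated with the cost of exploring it. This is why we work with second moments. We write $\|\cdot\|$ for the $L^2$ norm.

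\noindent{\bf Proof of Proposition \ref{p:explore}(b).}
Set
\[
A_0=1-\frac1{4M_0},\qquad A_1=1,\qquad A_k=M_k^{10^{-5}}\quad\text{for }k\ge2 .
\]
Choose $\eta\in(0,10^{-6}]$ so small that $M_1^{2\eta}\le1+1/(10M_0)$. We claim that
\begin{equation}\label{e:A}
M_0^\eta\Big(1-\frac1{2M_0}\Big)A_1\le A_0,\qquad M_k^\eta\big(A_{k-1}+M_k^{-1/50}A_{k+1}\big)\le A_k\quad\text{for }k\ge1 .
\end{equation}
The first inequality is immediate from the choice of $\eta$. For $k=1$, we have $M_1^{-1/50}A_2=M_0^{-19/10}\le1/(8M_0)$, so the left-hand side is at most $\big(1+\frac1{10M_0}\big)\big(1-\frac1{8M_0}\big)\le1$. For $k\ge2$, we have $A_{k-1}\le M_k^{10^{-7}}$ and $M_k^{-1/50}A_{k+1}\le1$, so the left-hand side is at most $2M_k^{\eta+10^{-7}}\le A_k$.

If $r<M^2$, then $N\le2r(|I|+6w)$ and $r^\eta\le M_k^{2\eta}\le4A_k$, which gives the desired bound. Let $r\ge M^2$, and put
\[
U=8h^{1-\eta}(|I|+20w),\qquad\text{so that}\qquad MU=M^\eta\cdot8r^{1-\eta}(|I|+20w).
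\]
By \eqref{e:A}, it suffices to prove that
\begin{equation}\label{e:goal}
\|N\|\le
\begin{cases}
(M-\frac12)A_1U&\text{if }k=0,\\[2pt]
M\big(A_{k-1}+M^{-1/50}A_{k+1}\big)U&\text{if }k\ge1 .
\end{cases}
\end{equation}

Consider a call in Step~1, at level $k'$ say. Since $\lambda_{k'}^3h^{2/3}\le w/2$, we have $|I^+|+20\lambda_{k'}^3h^{2/3}\le|I|+20w$. By the inductive hypothesis, the number of queries in this call has norm at most $A_{k'}U$. Step~1 thus contributes at most $(M-1)A_1U$ to $\|N\|$ when $k=0$, and at most $MA_{k-1}U$ when $k\ge1$.

For Step~3, let $N_{j,D}$ be the number of queries that $\Explore(k+1,h,D,jh)$ would make. It is a function of the weights in slab $j$. By the inductive hypothesis,
\[
\|N_{j,D}\|\le8A_{k+1}h^{1-\eta}\big(1+20\lambda_{k+1}^3\big)h^{2/3}\le8A_{k+1}h^{1-\eta}\lambda^4h^{2/3}.
\]
There are at most $(|I|+20w)h^{-2/3}$ cells, so
\[
\sum_D\|N_{j,D}\|\le X:=\lambda^4A_{k+1}U .
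\]
Let $\mathsf L_{j,D}$ be the event that $D$ is live in slab $j$, and set
\[
Y_j=\sum_D\mathbf 1_{\mathsf L_{j,D}}N_{j,D}\ \le\ \overline Y_j=\sum_DN_{j,D}.
\]

Suppose that $k=0$, and let $j=M/2$. Step~1 reads nothing in slab $j$, so $\mathsf L_{j,D}$ is independent of $N_{j,D}$. Lemma~\ref{l:live} gives $\|Y_j\|\le\rho^{1/2}X\le A_1U/2$. This proves \eqref{e:goal} for $k=0$.

Suppose that $k\ge1$. We always have $\E[Y_jY_{j'}]\le X^2$. If $j$ is inner and $j'\ne j$, then $N_{j,D}$ and $\overline Y_{j'}$ are independent, and the Cauchy--Schwarz inequality gives
\[
\E[Y_jY_{j'}]\le\sum_D\P(\mathsf L_{j,D})^{1/2}\,\big\|N_{j,D}\overline Y_{j'}\big\|
\le\rho^{1/2}\sum_D\|N_{j,D}\|\,\big\|\overline Y_{j'}\big\|\le\rho^{1/2}X^2 .
\]
The number of other pairs $(j,j')$ is at most $M+(2\theta M+2)M\le\rho^{1/2}M^2$. Therefore
\[
\Big\|\sum_jY_j\Big\|\le2\rho^{1/4}MX\le2\lambda^5M^{-1/48}\cdot MA_{k+1}U\le M^{-1/50}\cdot MA_{k+1}U,
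\]
where the last inequality uses \eqref{e:small}. This proves \eqref{e:goal} for $k\ge1$. \qed

\section{Few points pass the test: Proof of Proposition \ref{p:rare}}\label{s:records}
We bound the increments of $F_t$ from below by those of a random walk with drift of order $-\sigma$. For $\Delta/\sigma$ steps, this drift has an effect of order only $\Delta$. Since $\Delta/\sigma$ is much larger than $\Delta^2$, the walk is unlikely to stay below a multiple of $\Delta$ for so long.

\noindent{\bf Proof of Proposition \ref{p:rare}.}
Let $B^-$ be the downward Busemann walk of slope $-\sigma$ at time $t$, and let $B^+$ be the upward Busemann walk of slope $-\sigma$ at time $t+\frac12$. They depend on disjoint sets of weights, so they are independent.

Take the downward ray of slope $-\sigma$ from $(a+4w,t)$, and the upward ray of slope $-\sigma$ from $(a+4w+\frac12,t+\frac12)$. Recall that $\sigma\theta r\ge100w$. By Theorem~\ref{t:rays}, with probability at least $1-Ce^{-c\lambda}$, the first ray passes to the left of $p_0$ and the second passes to the left of $q_0$. Assume that this is so. As rays of one slope do not cross, it is then also so for the rays that start further to the left.

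Let $x\le y$ be integers in $K_4$. The downward ray from $(y,t)$ meets the geodesic from $p_0$ to $(x,t)$. For $q$ on this ray at a negative time, Lemma~\ref{l:order}(b) gives
\[
T(p_0;y,t)-T(p_0;x,t)\ge T(q;y,t)-T(q;x,t).
\]
Letting $q$ tend to infinity, we obtain
\begin{equation}\label{e:minus}
T(p_0;y,t)-T(p_0;x,t)\ge B^-(y)-B^-(x).
\end{equation}
For $z\in\Z+\frac12$ within distance $\frac12$ of $K_4$, write $g(z)=G(z,t+\frac12;q_0)$. The same argument, with upward rays, gives
\begin{equation}\label{e:plus}
g(z')-g(z)\ge B^+(z')-B^+(z)\qquad\text{for }z\le z' .
\end{equation}

Let $b=\max D$ and $\ell=\lfloor\Delta/\sigma\rfloor=\lfloor\lambda^4M^{1/6}h^{2/3}\rfloor$. Then $h^{2/3}\le\ell\le w$, and in particular $b+\ell\in K_4$. Note that $T(x,t;q_0)=\max\{g(x-\frac12),g(x+\frac12)\}$, and let $x'\in\{x\pm\frac12\}$ attain this maximum. Suppose that $x\in D$ satisfies \eqref{e:near}. Then \eqref{e:minus} and \eqref{e:plus} show that, for $0\le i\le\ell$,
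\begin{equation}\label{e:walk}
B^-(b+i)-B^-(x)+B^+(b+i+\tfrac12)-B^+(x')\le F_t(b+i)-F_t(x)\le2\Delta .
\end{equation}

We now remove the drift. In the representation of Theorem~\ref{t:bus}, replace each increment $\xi/(1-\alpha)-\xi'/\alpha$ with $2(\xi-\xi')$. This produces two independent symmetric walks $\widetilde B^\pm$, and changes each increment by at most $C\sigma(\xi+\xi')$. As $x$ and $i$ vary, \eqref{e:walk} involves at most $2\ell$ increments of each walk, and so at most $8\ell$ exponential variables. By Chebyshev's inequality, their sum is at most $16\ell$ with probability at least $1-C/\ell$. In that case the left-hand side of \eqref{e:walk} changes by at most $C\sigma\ell\le C\Delta$.

By the second bound in \eqref{e:rw}, with probability at least $1-Ce^{-c\lambda}$,
\[
|\widetilde B^-(x)-\widetilde B^-(b)|\le\Delta\quad\text{and}\quad|\widetilde B^+(x\pm\tfrac12)-\widetilde B^+(b+\tfrac12)|\le\Delta\qquad\text{for all }x\in D .
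\]
Hence, outside an event of probability $Ce^{-c\lambda}+C/\ell$, the existence of $x\in D$ satisfying \eqref{e:near} forces the symmetric random walk
\[
Z_i=\widetilde B^-(b+i)-\widetilde B^-(b)+\widetilde B^+(b+i+\tfrac12)-\widetilde B^+(b+\tfrac12)
\]
to stay below $C\Delta$ for $\ell$ steps. By the first bound in \eqref{e:rw}, this has probability at most
\[
C\Delta\,\ell^{-1/2}\le C(\Delta\sigma)^{1/2}=C\lambda^2M^{-1/12}.
\]
Since $1/\ell\le M^{-1/12}$, the proposition follows. \qed

\section{Lower bound on the number of queries: Proof of Theorem \ref{t:lower}}
As in \cite{OS}, we correlate the quantity of interest with the sum of the centred weights that the algorithm reads.

\noindent{\bf Proof of Theorem \ref{t:lower}.}
Let $\Lambda$ be the finite set of sites, other than the origin, that lie on some path from $(0,0)$ to $(0,n)$. Put
\[
W=\sum_{v\in\Lambda}\mathbf 1_{v\in S}\,(\omega_v-1).
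\]
The event $\{v\in S\}$ does not depend on $\omega_v$, so $\E W=0$. For $v\ne v'$, the event that both sites are read, with $v'$ read first, does not depend on $\omega_v$ either. The cross terms in $\E W^2$ therefore vanish, and $\E W^2\le\E|S|$.

Fix $v\in\Lambda$, and condition on the auxiliary randomness and on all weights except $\omega_v$. Then $T_n=f(\omega_v)$, where $f$ is convex and Lipschitz, and $f'(\omega_v)=\mathbf 1_{v\in\Gamma_n}$ almost surely. Integrating by parts, and using that increasing functions of $\omega_v$ are positively correlated, we find that
\[
\E\big[(\omega_v-1)f(\omega_v)\big]=\E\big[\omega_vf'(\omega_v)\big]\ge\E f'(\omega_v).
\]
Multiply by $\mathbf 1_{v\in S}$, remove the conditioning, and sum over $v$. This gives $\operatorname{Cov}(W,T_n)\ge\E|S\cap\Gamma_n|$, and \eqref{e:lower} follows from the Cauchy--Schwarz inequality.

Theorem~\ref{t:dev} implies that $\Var(T_n)\le Cn^{2/3}$. Suppose that an algorithm outputs $\Gamma_n$ with probability at least $1/2$. Let it also read the path that it outputs, which takes at most $2n$ further queries. The modified algorithm has $\E|S\cap\Gamma_n|\ge n$. By \eqref{e:lower}, the original algorithm satisfies $\E|S|+2n\ge cn^{4/3}$, as required.

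Suppose instead that an algorithm outputs $T_n$ with probability at least $1/2$. Fix $v\in\Lambda$ and condition as before. If $v\notin S$, the output does not depend on $\omega_v$, whereas $T_n$ is strictly increasing on the set of values of $\omega_v$ for which $v\in\Gamma_n$. So the probability that $v\in\Gamma_n\setminus S$ and the output is correct is zero. It follows that $\P(\Gamma_n\subset S)\ge1/2$. Thus $\E|S\cap\Gamma_n|\ge n$, and \eqref{e:lower} again gives the bound. \qed

\end{document}
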